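\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\ad}{\mathsf{ad}}
\DeclareMathOperator{\Aut}{\mathsf{Aut}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Ker}{\mathsf{Ker}}
\DeclareMathOperator{\tr}{\mathsf{tr}}
\newcommand{\br}{\mathsf{br}}
\newcommand{\YB}{\mathsf{Y}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\lieh}{\mathfrak{h}}
\newcommand{\lieA}{\mathfrak{A}}
\newcommand{\lieB}{\mathfrak{B}}
\newcommand{\lieD}{\mathfrak{D}}
\newcommand{\lieF}{\mathfrak{F}}
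\newcommand{\lieI}{\mathfrak{I}}
\newcommand{\lieJ}{\mathfrak{J}}
\newcommand{\lieL}{\mathfrak{L}}
\newcommand{\lieO}{\mathfrak{O}}
\newcommand{\lar}{\longrightarrow}
\newcommand{\ps}{[\![t]\!]}
\newcommand{\ls}{(\!(t)\!)}

\begin{document}

\title[Classical Yang--Baxter triples]{Classical Yang--Baxter triples and the existence of a spectral parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the classical Yang--Baxter equation as an algebraic equation for three independent tensors over complex simple Lie algebras. We prove that any solution whose components generate the given Lie algebras consists of three values of an essentially unique elliptic, trigonometric or rational $r$-matrix. Hence the Belavin--Drinfeld trichotomy holds without assuming that a spectral parameter exists. The proof uses Manin triples of free Lie bialgebras and orders in loop algebras. As an application, we obtain a converse to the construction of Gaudin Hamiltonians for every simple Lie algebra and any number $N \ge 3$ of sites.
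\end{abstract}

\maketitle

\section{Introduction}

\noindent
In statistical mechanics, the Yang--Baxter equation first appears as a relation
$$A^{12} B^{13} C^{23} = C^{23} B^{13} A^{12}$$
between three matrices. The spectral parameter is discovered only when this relation is solved. For the eight-vertex model, Baxter \cite{Baxter} found that $A, B, C$ are values of one elliptic function. Krichever \cite{Krichever} described all triples of $4 \times 4$ matrices in general position in terms of elliptic curves; further cases in this dimension are treated in \cite{HV}. Bellon, Maillard and Viallet \cite{BMV} proposed to explain the spectral parameter in any dimension by an infinite discrete group of symmetries of the relation. This mechanism leaves open whether the orbit of a given triple is infinite modulo gauge transformations, whether it lies on a curve, and whether the three matrices belong to the same family.

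\smallskip
\noindent
This paper deals with the same problem for the \emph{classical} Yang--Baxter equation. Let $\lieg_1, \lieg_2, \lieg_3$ be finite dimensional complex simple Lie algebras. We say that tensors $a \in \lieg_1 \otimes \lieg_2$, $b \in \lieg_1 \otimes \lieg_3$ and $c \in \lieg_2 \otimes \lieg_3$ form a \emph{Yang--Baxter triple} if
\begin{equation}\label{E:Triple}
\YB(a, b, c) := [a^{12}, b^{13}] + [a^{12}, c^{23}] + [b^{13}, c^{23}] = 0
\end{equation}
in $\lieg_1 \otimes \lieg_2 \otimes \lieg_3$. Here $[(x \otimes y)^{12}, (x' \otimes z)^{13}] = [x, x'] \otimes y \otimes z$, and likewise for the other two terms. In this form the equation governs Gaudin's magnets \cite{Gaudin}. Given a simple Lie algebra $\lieg$ and couplings $r_{ij} = - r_{ji}^{21} \in \lieg \otimes \lieg$ for $1 \le i \ne j \le N$, the Hamiltonians
\begin{equation}\label{E:Gaudin}
H_i = \sum_{j \ne i} r_{ij}^{ij} \in U(\lieg)^{\otimes N}
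\end{equation}
commute if and only if all $(r_{ij}, r_{ik}, r_{jk})$ are Yang--Baxter triples. For $\mathfrak{sl}_2(\CC)$ and diagonal couplings, Gaudin solved these equations in terms of rational, trigonometric and elliptic functions.

\smallskip
\noindent
For an arbitrary $\lieg$, one obtains solutions by putting $r_{ij} = r(u_i - u_j)$ (see \cite{Jurco}), where $r$ is a meromorphic solution of the functional equation
\begin{equation}\label{E:CYBE}
\YB\bigl(r(u), r(u+v), r(v)\bigr) = 0.
\end{equation}
Belavin and Drinfeld \cite{BD} proved that any non-degenerate solution of (\ref{E:CYBE}) is elliptic, trigonometric or rational, and listed those of the first two types. The rational ones were studied by Stolin \cite{Stolin}. The equation with two spectral parameters reduces to (\ref{E:CYBE}) by \cite{BD2}. All non-degenerate solutions come from sheaves of Lie algebras on plane cubics \cite{BG, AB, Abedin}, and by a result of Abedin \cite{Abedin} this remains true for formal solutions. Each of these theorems starts from a function or a series in the spectral parameter, and its pole on the diagonal is the main tool. They do not tell whether the algebraic equation (\ref{E:Triple}) has other solutions. To our knowledge, this question has been open for every simple Lie algebra of rank at least two, even for non-degenerate $a, b, c$.

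\smallskip
\noindent
Call a tensor in $\lieg_i \otimes \lieg_j$ \emph{generating} if it lies neither in $\mathfrak{a} \otimes \lieg_j$ nor in $\lieg_i \otimes \mathfrak{a}$ for a proper Lie subalgebra $\mathfrak{a}$. Any non-degenerate tensor is generating. We prove that \emph{for any Yang--Baxter triple of generating tensors there exist a simple Lie algebra $\lieg$, isomorphisms $\varphi_i: \lieg \to \lieg_i$, a non-degenerate meromorphic solution $r$ of (\ref{E:CYBE}) and $u_1, u_2, u_3 \in \CC$ such that}
\begin{gather*}
a = (\varphi_1 \otimes \varphi_2)\, r(u_1 - u_2), \qquad b = (\varphi_1 \otimes \varphi_3)\, r(u_1 - u_3), \\
c = (\varphi_2 \otimes \varphi_3)\, r(u_2 - u_3).
\end{gather*}
The assumption is also necessary, because all values of a non-degenerate solution of (\ref{E:CYBE}) are generating. The same result holds for families $(r_{ij})$ indexed by any set with at least three elements, and $r$ is unique after a natural normalization; see Theorem \ref{T:Main}. In particular, every commuting family (\ref{E:Gaudin}) with generating couplings and $N \ge 3$ is the Gaudin model of a Belavin--Drinfeld $r$-matrix. Theorem \ref{T:Gaudin} extends this to Hamiltonians with magnetic fields and shows that, for non-degenerate couplings, skew-symmetry need not be assumed.

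\smallskip
\noindent
The proof has three steps. First, we show that a quadratic differential equation $r' = Q(r)$ carries Yang--Baxter triples to Yang--Baxter triples. For solutions of (\ref{E:CYBE}), this differential equation goes back to \cite{BD2}; see also \cite[Subsection 6.4]{AB}. Its flow can be viewed as a classical counterpart of the symmetries from \cite{BMV}.

\smallskip
\noindent
The main difficulty is that the flow might act on a given triple by mere gauge transformations, in which case no parameter appears. The second step excludes this. The tensor $a$ defines a Lie algebra $\lieL$, which is a sum of two free Lie algebras and maps to the Drinfeld double of each of them. The tensors $b$ and $c$ provide finite dimensional quotients of $\lieL$. We show that such quotients can exist only if the weights of a certain graded Lie algebra are bounded. Here we use a theorem of Kostant \cite{Kostant} and a computation of the kind used by Kac in \cite{Kac}. This step is similar in spirit to the proofs that certain lattices in products of two trees or buildings have few finite quotients \cite{BM, CR}.

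\smallskip
\noindent
Third, we prove that the trajectory of $a$ reaches a pole in finite time. For this we pass from a bounded subalgebra of $\lieg_1\ls$ to an order and to its special fibre. This technique was applied to rational solutions of (\ref{E:CYBE}) by Stolin \cite{Stolin} and to trigonometric ones by Abedin and Burban \cite{AB}.

\smallskip
\noindent
A different result on the existence of a spectral parameter was recently obtained by Sanatani, Shiraishi and Ishii \cite{SSI}. They reconstruct a regular quantum $R$-matrix from its derivative at the regular point. In our problem the analogue of that point, namely the pole of $r$, is not given in advance.

\medskip
\noindent
The text is organized as follows.

\smallskip
\noindent
Section \ref{S:Triples} contains basic properties of Yang--Baxter triples and the construction of the flow; see Proposition \ref{P:Flow}.

\smallskip
\noindent
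In Section \ref{S:Manin} we study the Lie algebra $\lieL$. The principal result there is Theorem \ref{T:NonStationary}, which states that the flow is never tangent to the gauge orbit of a generating triple.

\smallskip
\noindent
Section \ref{S:Bounded} deals with degenerations of triples over $\CC\ls$. It leads to Theorem \ref{T:Poles} on the existence of poles.

\smallskip
\noindent
Theorems \ref{T:Main} and \ref{T:Gaudin} are proved in Section \ref{S:Main}. In Section \ref{S:Explicit} we express the underlying cubic curve through invariants of a single tensor. The appendix describes the geometric meaning of our constructions.

\smallskip
\noindent
\textit{List of notation}.

\smallskip
\noindent
$-$ The ground field is $\CC$. The letters $\lieg, \lieg', \lieg_i$ stand for finite dimensional simple Lie algebras, $\kappa$ for the Killing form and $\gamma \in \lieg \otimes \lieg$ for its Casimir element. The form $\kappa \otimes \kappa$ on $\lieg_1 \otimes \lieg_2$ is written as $(-,-)$. The map $\br: \lieg \otimes \lieg \to \lieg$ is the Lie bracket, and $\wedge^2 \lieg \subset \lieg \otimes \lieg$ is spanned by the tensors $x \wedge y = x \otimes y - y \otimes x$.

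\smallskip
\noindent
$-$ A dot denotes the natural action of a Lie algebra. Thus $(x \cdot \xi)(y) = \xi([y, x])$ for $\xi \in \lieg^*$, and $x \cdot \rho = [x \otimes 1 + 1 \otimes x, \rho]$ for $\rho \in \lieg \otimes \lieg$. A cocycle is always a $1$-cocycle. The sign $\dotplus$ denotes a direct sum of vector subspaces.

\smallskip
\noindent
$-$ For $a = \sum_\alpha x_\alpha \otimes y_\alpha \in \lieg_1 \otimes \lieg_2$ and $\eta \in \lieg_2^*$ we put
$$
a_\eta = \sum_\alpha \eta(y_\alpha) x_\alpha, \qquad a^{21} = \sum_\alpha y_\alpha \otimes x_\alpha, \qquad Q(a) = \sum_{\alpha, \beta} [x_\alpha, x_\beta] \otimes [y_\alpha, y_\beta].
$$

\section{Yang--Baxter triples and a quadratic differential equation}\label{S:Triples}

\subsection{Generalities on Yang--Baxter triples}
The elements $a_\eta \in \lieg_1$ are the \emph{left components} of $a \in \lieg_1 \otimes \lieg_2$. The elements $(\xi \otimes 1)(a) \in \lieg_2$ for $\xi \in \lieg_1^*$ are its \emph{right components}.

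\begin{definition}
The tensor $a$ is \emph{generating} if its left components generate $\lieg_1$ and its right components generate $\lieg_2$. It is \emph{non-degenerate} if the map $\eta \mapsto a_\eta$ is bijective. A \emph{generating triple} is a Yang--Baxter triple of generating tensors.
\end{definition}

\noindent
Given a Yang--Baxter triple, we also write $(r_{12}, r_{13}, r_{23}) = (a, b, c)$ and $r_{ji} = - r_{ij}^{21}$. A transposition of indices changes (\ref{E:Triple}) only by a sign and a permutation of the tensor factors. Hence $(r_{ij}, r_{ik}, r_{jk})$ is a Yang--Baxter triple for any permutation $(i,j,k)$ of $(1,2,3)$. We refer to this as the \emph{symmetry} of (\ref{E:Triple}). The following standard facts will be used repeatedly.

\smallskip
\noindent
1. (Goursat) A Lie subalgebra of $\lieg_1 \times \lieg_2$ which surjects onto both factors is either the whole product or the graph of an isomorphism $\varphi: \lieg_2 \to \lieg_1$. Its invariants in $\lieg_1 \otimes \lieg_2$ are zero in the first case, and are the multiples of $(\varphi \otimes 1)\gamma$ in the second.

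\smallskip
\noindent
2. (Burnside) Let $K \supseteq \CC$ be a field. If $x_1, \dots, x_k$ generate the Lie algebra $\lieg \otimes K$ over $K$, then the operators $\ad_{x_i}$ generate the associative $K$-algebra $\End_K(\lieg \otimes K)$.

\smallskip
\noindent
3. Generating tensors form a Zariski open set, since the condition says that some determinants of iterated commutators do not vanish.

\smallskip
\noindent
4. A cocycle is determined by its values on a set of generators. Any cocycle on $\lieg$ with values in a finite dimensional module is a coboundary (Whitehead).

\begin{lemma}\label{L:NoConstant}
Let $a \in \lieg \otimes \lieg'$ be generating. Then there is no $\rho \in \lieg \otimes \lieg$ such that $\YB(\rho, a, a) = 0$.
\end{lemma}

\begin{proof}
The equation $\YB(\rho, a, a) = 0$ means that
\begin{equation}\label{E:Rho}
a_\eta \cdot \rho = (1 \otimes 1 \otimes \eta)[a^{13}, a^{23}] \quad \mbox{for all } \eta \in (\lieg')^*.
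\end{equation}
The right-hand side is skew-symmetric, so we may assume that $\rho \in \wedge^2 \lieg$. Put $\delta(x) = x \cdot \rho$. By (\ref{E:Rho}), the map $\eta \mapsto a_\eta$ intertwines the transpose of the bracket of $\lieg'$ with $\delta$. Hence $\delta$ satisfies the co-Jacobi identity on all $a_\eta$. The co-Jacobi expression at $x$ equals $x \cdot \YB(\rho, \rho, \rho)$ up to sign; see \cite{ES}. Since the $a_\eta$ generate $\lieg$, the tensor $\YB(\rho, \rho, \rho) \in \wedge^3 \lieg$ is invariant, and the transpose of $\delta$ is a Lie bracket on $\lieg^*$. The map $\pi: \lieg^* \to \lieg'$, $\xi \mapsto (\xi \otimes 1)(a)$, is a homomorphism. It is surjective because $a$ is generating.

\smallskip
\noindent
The space $(\wedge^3 \lieg)^{\lieg}$ is spanned by $\YB(\gamma, \gamma, \gamma)$, and for $s = \rho + \lambda \gamma$ we have $\YB(s,s,s) = \YB(\rho, \rho, \rho) + \lambda^2 \YB(\gamma, \gamma, \gamma)$. Choose $\lambda \in \CC$ for which this vanishes, and define $s_\pm: \lieg^* \to \lieg$ by $s_\pm(\xi) = (\xi \otimes 1)(\rho \pm \lambda \gamma)$. The equation $\YB(s,s,s) = 0$ reads $(\delta \otimes 1)(s) = [s^{13}, s^{23}]$, so both $s_\pm$ are homomorphisms. The transpose of $s_+$ is $-s_-$, and
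\begin{equation}\label{E:DualBracket}
[\xi, \xi'] = s_+(\xi) \cdot \xi' - s_-(\xi') \cdot \xi \quad \mbox{for all } \xi, \xi' \in \lieg^*.
\end{equation}
Thus $\pi(\Ker s_+)$ and $\pi(\Ker s_-)$ are commuting ideals of $\lieg'$, and one of them is zero. Changing the sign of $\lambda$ if necessary, we have $\pi(\Ker s_+) = 0$. Then all $a_\eta$ lie in the annihilator of $\Ker s_+$, which is the subalgebra $s_-(\lieg^*)$. It follows that $s_-$ and $s_+$ are bijective.

\smallskip
\noindent
If $\lambda \ne 0$, then $s_+ - s_-$ is bijective as well. So the automorphism $s_+ s_-^{-1}$ of $\lieg$ has no non-zero fixed vector, whereas every automorphism of a simple Lie algebra has one \cite{Jacobson}. If $\lambda = 0$, then (\ref{E:DualBracket}) says that $s_+^{-1}: \lieg \to \lieg^*$ is a cocycle. Hence it has the form $x \mapsto x \cdot \xi_0$. Such a map is never injective, since any element of $\lieg$ has a non-zero centralizer.
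\end{proof}

\begin{corollary}\label{C:Product}
Let $(a,b,c)$ be a generating triple. Then the pairs $(b_\zeta, c_\zeta)$ for $\zeta \in \lieg_3^*$ generate $\lieg_1 \times \lieg_2$. In particular, the linear map $x \mapsto [x^{12}, b^{13} + c^{23}]$ is injective on $\lieg_1 \otimes \lieg_2$. By symmetry, each of $a, b, c$ is the only tensor which forms a Yang--Baxter triple with the other two.
\end{corollary}

\begin{proof}
Otherwise these pairs lie in the graph of an isomorphism $\varphi: \lieg_2 \to \lieg_1$, i.e.~$b = (\varphi \otimes 1)c$. Then $\YB\bigl((1 \otimes \varphi)a, b, b\bigr) = 0$, contrary to Lemma \ref{L:NoConstant}.
\end{proof}

\subsection{Review of solutions with a spectral parameter}
By an \emph{$r$-matrix} we mean a meromorphic solution $r: \CC \to \lieg \otimes \lieg$ of (\ref{E:CYBE}) which is non-degenerate at some point. The following results are due to Belavin and Drinfeld \cite{BD}.

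\begin{theorem}\label{T:BD}
Any $r$-matrix satisfies $r(u) = - r^{21}(-u)$ and has a simple pole at $0$, whose residue is a non-zero multiple of $\gamma$. Its poles form a discrete subgroup $\Lambda \subset \CC$.
\end{theorem}

\noindent
One calls $r$ \emph{elliptic}, \emph{trigonometric} or \emph{rational} if $\Lambda$ has rank $2$, $1$ or $0$. By \cite[Theorem 1.1]{BD}, it is then gauge equivalent to an elliptic function, a rational function of an exponential or a rational function, respectively.

\smallskip
\noindent
The Casimir operator acts on $\lieg$ as the identity. Therefore $(1 \otimes \br)[x^{13}, \gamma^{23}] = -x$ for any $x \in \lieg \otimes \lieg$. Since $Q(x) = (1 \otimes \br)[x^{12}, x^{13}]$ and $[\gamma^{12}, \gamma^{13}] = [\gamma^{13}, \gamma^{23}]$, we get
\begin{equation}\label{E:QGamma}
Q(\gamma) = - \gamma.
\end{equation}

\begin{lemma}\label{L:Values}
Let $r$ be an $r$-matrix. Then $r(u_0)$ is generating for any $u_0 \notin \Lambda$.
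\end{lemma}

\begin{proof}
We use a differential identity from \cite{BD2}. Write $r(v) = \lambda \gamma/v + r_0 + O(v)$. The constant term of (\ref{E:CYBE}) with respect to $v$ is
$$
[r^{12}(u), r^{13}(u)] + [r^{12}(u) + r^{13}(u), r_0^{23}] + \lambda [r'(u)^{13}, \gamma^{23}] = 0.
$$
Applying $1 \otimes \br$, we obtain $\lambda r' = Q(r) + [r, 1 \otimes \br(r_0)]$. For any subalgebra $\mathfrak{a} \subseteq \lieg$, the right-hand side is a vector field tangent to $\mathfrak{a} \otimes \lieg$. So if $r(u_0) \in \mathfrak{a} \otimes \lieg$, then all values of $r$ lie in $\mathfrak{a} \otimes \lieg$, and $\mathfrak{a} = \lieg$. The claim on the right components follows by skew-symmetry.
\end{proof}

\begin{definition}
An $r$-matrix is \emph{normalized} if $r' = Q(r)$. By (\ref{E:QGamma}), its residue at $0$ is then equal to $\gamma$.
\end{definition}

\subsection{The flow on Yang--Baxter triples}
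For any $a \in \lieg_1 \otimes \lieg_2$, let $a(u)$ be the holomorphic germ defined by $a'(u) = Q(a(u))$ and $a(0) = a$. We call it the \emph{trajectory} of $a$. Note that the trajectory of $-a^{21}$ is $-a(-u)^{21}$.

\begin{proposition}\label{P:Flow}
Let $(a, b, c)$ be a Yang--Baxter triple.
\begin{enumerate}
\item[(a)] For all small $u$ and $v$ we have
\begin{equation}\label{E:ThreeFunctions}
\YB\bigl(a(u), b(u+v), c(v)\bigr) = 0.
\end{equation}
\item[(b)] If the triple is generating, then the three trajectories extend to meromorphic functions on $\CC$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Choose a basis $(e_\alpha)$ of $\lieg_1$ and write $a = \sum e_\alpha \otimes a^\alpha$ and $b = \sum e_\alpha \otimes b^\alpha$. The elements $s^\alpha = (a^\alpha, b^\alpha) \in \lieg_2 \times \lieg_3$ act on $\lieg_2 \otimes \lieg_3$, and
$$
\YB(a,b,c) = \sum [e_\beta, e_\nu] \otimes a^\beta \otimes b^\nu + \sum e_\beta \otimes s^\beta \cdot c.
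$$
Let $T_{a,b}$ be the operator $\sum \ad_{e_\alpha} \otimes\, s^\alpha$ on $\lieg_1 \otimes (\lieg_2 \otimes \lieg_3)$. Then $2 T_{a,b}$ maps the second sum to
$$
\sum [e_\alpha, e_\beta] \otimes [s^\alpha, s^\beta] \cdot c = [Q(a)^{12} + Q(b)^{13}, c^{23}].
$$
It maps the first sum to
$$
2 \sum [e_\alpha, [e_\beta, e_\nu]] \otimes \bigl([a^\alpha, a^\beta] \otimes b^\nu + a^\beta \otimes [b^\alpha, b^\nu]\bigr).
$$
We antisymmetrize the first term in $\alpha, \beta$ and the second one in $\alpha, \nu$. By the Jacobi identity, the result is $[Q(a)^{12}, b^{13}] + [a^{12}, Q(b)^{13}]$. These identities hold for arbitrary tensors, hence
$$
\frac{d}{du} \YB\bigl(a(u), b(u), c\bigr) = 2\, T_{a(u), b(u)} \YB\bigl(a(u), b(u), c\bigr).
$$
This is a linear differential equation with zero initial value. So $(a(u), b(u), c)$ is a Yang--Baxter triple. By symmetry, moving the last two tensors of a Yang--Baxter triple along their trajectories also gives a Yang--Baxter triple. Applying this to $(a(u), b(u), c)$, we get (\ref{E:ThreeFunctions}).

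\smallskip
\noindent
(b) Equation (\ref{E:Triple}) is an inhomogeneous linear system for each of the three tensors. By Corollary \ref{C:Product} and Cramer's rule, there are rational maps $\Phi_1, \Phi_2, \Phi_3$, regular at $(b,c)$, $(a,c)$ and $(a,b)$ respectively, which express each member of a nearby Yang--Baxter triple through the other two. For small $u$, part (a) gives
$$
a(2u) = \Phi_1\bigl(b(u), c(-u)\bigr), \quad b(2u) = \Phi_2\bigl(a(u), c(u)\bigr), \quad c(2u) = \Phi_3\bigl(a(-u), b(u)\bigr).
$$
The denominators do not vanish at $u = 0$. So if the trajectories are meromorphic for $|u| < R$, then they are meromorphic for $|u| < 2R$.
\end{proof}

\section{Free Lie bialgebras and their Manin triples}\label{S:Manin}

\subsection{Basic facts on free Lie bialgebras}\label{SS:Free}
Let $\lieF = \bigoplus_{k \ge 1} \lieF_k$ be the free Lie algebra on $\lieF_1 = \lieg^*$, and let $\lieF_{\le k} = \lieF_1 \oplus \dots \oplus \lieF_k$. There is a unique cocycle $\delta: \lieF \to \wedge^2 \lieF$ such that $\delta(\xi)(x \otimes y) = \xi([x,y])$ for $\xi \in \lieg^*$ and $x, y \in \lieg$. Its co-Jacobi expression is again a cocycle and vanishes on $\lieg^*$. Hence $(\lieF, \delta)$ is a Lie bialgebra. By induction,
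\begin{equation}\label{E:Degree}
\delta(\lieF_k) \subseteq \bigoplus_{p + q = k+1} \lieF_p \otimes \lieF_q.
\end{equation}
Let $\lieF^*$ be the full dual space, with the bracket $[\phi, \psi] = (\phi \otimes \psi) \circ \delta$. The Drinfeld double $\lieD = \lieF \dotplus \lieF^*$ is the Lie algebra which contains $\lieF$ and $\lieF^*$ as subalgebras and in which
\begin{equation}\label{E:Double}
[\phi, f] = \phi \circ \ad_f + (1 \otimes \phi)\delta(f) \quad \mbox{for } \phi \in \lieF^*,\ f \in \lieF.
\end{equation}
The form $\langle f + \phi, f' + \phi' \rangle = \phi(f') + \phi'(f)$ is invariant, so that $\lieD = \lieF \dotplus \lieF^*$ is a Manin triple; see \cite{Drinfeld, ES}, and \cite{EK} for the infinite dimensional case. We record three consequences of (\ref{E:Degree}) and (\ref{E:Double}).

\smallskip
\noindent
1. We have $\lieF^* = \prod_k \lieF_k^*$ and $[\lieF_p^*, \lieF_q^*] \subseteq \lieF_{p+q-1}^*$. The annihilator $\lieJ_k$ of $\lieF_{\le k-1}$ is an ideal of finite codimension in $\lieF^*$. Let $\sigma_k: \lieF^* \to \lieF_k^*$ be the projection. For $\phi \in \lieJ_p$ and $\psi \in \lieJ_q$ we have $[\phi, \psi] \in \lieJ_{p+q-1}$ and $\sigma_{p+q-1}[\phi, \psi] = [\sigma_p \phi, \sigma_q \psi]$. In particular, $\sigma_1$ is a homomorphism onto the subalgebra $\lieF_1^* = \lieg$.

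\smallskip
\noindent
2. For $x \in \lieg$, the operator $\ad_x$ preserves $\lieF$ and acts there as the derivation extending $\xi \mapsto x \cdot \xi$. We identify the $\lieg$-modules $\wedge^2 \lieg$ and $\lieF_2^*$ by the rule $y([\xi, \xi']) = (\xi \otimes \xi')(y)$. Then
\begin{equation}\label{E:Contraction}
[y, \xi] = (\xi \otimes 1)(y) \in \lieg \quad \mbox{for } y \in \wedge^2 \lieg,\ \xi \in \lieg^*.
\end{equation}

\smallskip
\noindent
3. Let $\phi \in \lieJ_k$, and let $f \in \lieF_{\le k}$ have the component $f_k$ in degree $k$. Then
\begin{equation}\label{E:Moment}
(1 \otimes \phi)\delta(f) \in \lieg^*, \quad \mbox{and its value at } x \in \lieg \mbox{ is } [x, \sigma_k \phi](f_k).
\end{equation}

\smallskip
\noindent
Fix a Cartan subalgebra $\lieh \subset \lieg$ and a set of positive roots, with the highest root $\theta$. Choose root vectors such that $\kappa(e_\nu, e_{-\nu}) = 1$ and put $h_\nu = [e_\nu, e_{-\nu}]$. Then $\mu(h_\nu) = (\mu, \nu)$ is the usual scalar product of weights. Let
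$$
M = \Ker\bigl(\wedge^2 \lieg \stackrel{\br}\lar \lieg\bigr).
$$
If $\lieg$ has rank one, then $M = 0$. Otherwise, by a theorem of Kostant \cite{Kostant}, $M$ is a direct sum of pairwise non-isomorphic simple modules, whose lowest weight vectors are the tensors $e_{-\theta} \wedge e_{-\beta}$. Here $\beta$ runs over the roots for which $\theta - \beta$ is a simple root.

\begin{lemma}\label{L:Growth}
Let $\Gamma_k \subseteq \lieF_k^*$, $k \ge 1$, be subspaces such that $\Gamma_1 = \lieg$ and $[\Gamma_p, \Gamma_q] \subseteq \Gamma_{p+q-1}$. If $\Gamma_2 \cap M \ne 0$, then there is a root $\beta$ such that $-(m \theta + \beta)$ is a weight of $\Gamma_{m+1}$ for all $m \ge 0$.
\end{lemma}

\begin{proof}
By Kostant's theorem, the submodule $\Gamma_2 \cap M$ contains $e_{-\theta} \wedge e_{-\beta}$ for some root $\beta = \theta - \alpha$ with $\alpha$ simple. Since $\theta - \beta$ is a root and $\theta + \beta$ is not, we have $(\theta, \beta) > 0$. Let $e = [e_\beta, e_{-\theta}]$, which is a root vector of weight $-\alpha$, and put
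$$
y = e_\beta \cdot (e_{-\theta} \wedge e_{-\beta}) = e \wedge e_{-\beta} + e_{-\theta} \wedge h_\beta \in \Gamma_2.
$$
Consider $\xi = \kappa(e_\theta, -)$ and $w_0 = \kappa(e_\beta, -)$ in $\lieg^*$, and let $w_m = \ad_\xi^m(w_0) \in \lieF_{m+1}$. Note that $\alpha \ne \theta$ and $\alpha \ne \beta$. Hence (\ref{E:Contraction}) gives $[y, \xi] = h_\beta$ and $[y, w_0] = -e$. Moreover, $[e, e_\theta] = [h_\theta, e_\beta] = (\theta, \beta) e_\beta$, so that $[\xi, [y, w_0]] = e \cdot \xi = (\theta, \beta) w_0$. For $m \ge 1$, the Leibniz rule in $\lieD$ yields
$$
[y, w_m] = \sum_{j=0}^{m-1} \ad_\xi^{m-1-j} [h_\beta, w_j] + \ad_\xi^m [y, w_0] = \Bigl(\sum_{j=0}^{m-1} (j\theta + \beta, \beta) + (\theta, \beta)\Bigr) w_{m-1}.
$$
The coefficient is positive. Hence $\ad_y^m(w_m)$ is a non-zero multiple of $w_0$, and
$$
\bigl\langle \ad_y^m(e_{-\beta}), w_m \bigr\rangle = (-1)^m \bigl\langle e_{-\beta}, \ad_y^m(w_m) \bigr\rangle \ne 0.
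$$
So $\ad_y^m(e_{-\beta}) \in \Gamma_{m+1}$ is a non-zero vector of weight $-(m\theta + \beta)$.
\end{proof}

\subsection{The Lie algebra of a generating triple}\label{SS:LieAlgebra}
Let $(a,b,c) = (r_{12}, r_{13}, r_{23})$ be a generating triple. We denote by $\lieF^{(i)}$, $\lieD^{(i)}$ and $\lieJ_k^{(i)}$ the objects of Subsection \ref{SS:Free} attached to $\lieg_i$. For $i \ne j$ we define homomorphisms of Lie algebras by their values on the generators $\eta \in \lieg_j^*$:
\begin{align*}
\lieF^{(j)} &\stackrel{\pi_{ij}}\lar \lieg_i, & \eta &\mapsto (1 \otimes \eta)(r_{ij}), \\
\lieF^{(j)} &\stackrel{\varepsilon_{ij}}\lar (\lieF^{(i)})^*, & \eta &\mapsto - \eta \circ \pi_{ji}.
\end{align*}
The maps $\pi_{ij}$ are surjective. From $r_{ji} = -r_{ij}^{21}$ we get $\sigma_1 \circ \varepsilon_{ij} = \pi_{ij}$ on the generators, hence on all of $\lieF^{(j)}$.

\smallskip
\noindent
Let $\lieL$ be the Lie algebra generated by the vector space $\lieg_1^* \oplus \lieg_2^*$ subject to the relations
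\begin{equation}\label{E:Relations}
[\eta, \xi] = \pi_{12}(\eta) \cdot \xi - \pi_{21}(\xi) \cdot \eta \quad \mbox{for } \xi \in \lieg_1^*,\ \eta \in \lieg_2^*.
\end{equation}
These relations do not change if the indices $1$ and $2$ are interchanged.

\begin{proposition}\label{P:L}
The Lie algebra $\lieL$ has the following properties.
\begin{enumerate}
\item[(a)] We have $\lieL = \lieF^{(1)} \dotplus \lieF^{(2)}$. For $f \in \lieF^{(1)}$ and $g \in \lieF^{(2)}$,
\begin{equation}\label{E:MixedBracket}
[g, f] = \bigl(1 \otimes \varepsilon_{12}(g)\bigr)\delta(f) - \bigl(1 \otimes \varepsilon_{21}(f)\bigr)\delta(g).
\end{equation}
\item[(b)] For such $f$ and $g$ we have $B(f,g) := \varepsilon_{12}(g)(f) = - \varepsilon_{21}(f)(g)$.
\item[(c)] There is an ideal $\lieI \subset \lieL$ of finite codimension such that $\lieI \cap (\lieg_1^* \oplus \lieg_2^*) = 0$.
\end{enumerate}
\end{proposition}

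\begin{proof}
(a) For $\xi \in \lieg_1^*$, $\eta \in \lieg_2^*$ and $f \in \lieF^{(1)}$ we have
$$
\varepsilon_{12}(\eta)\bigl([\xi, f]\bigr) = - \eta\bigl([\pi_{21}\xi, \pi_{21} f]\bigr) = - \varepsilon_{12}\bigl(\pi_{21}(\xi) \cdot \eta\bigr)(f).
$$
By (\ref{E:Double}), it follows that $[\varepsilon_{12}(\eta), \xi] = \pi_{12}(\eta) \cdot \xi - \varepsilon_{12}\bigl(\pi_{21}(\xi) \cdot \eta\bigr)$ in $\lieD^{(1)}$. So there is a homomorphism $\varepsilon_1: \lieL \to \lieD^{(1)}$ which induces the identity on $\lieF^{(1)}$ and $\varepsilon_{12}$ on $\lieF^{(2)}$. In the same way we get $\varepsilon_2: \lieL \to \lieD^{(2)}$. Composing $\varepsilon_i$ with the projection $\lieD^{(i)} \to \lieF^{(i)}$, we see that the natural map $\lieF^{(1)} \oplus \lieF^{(2)} \to \lieL$ is injective.

\smallskip
\noindent
By (\ref{E:Relations}), the subspace $\lieF^{(1)} + \lieg_2^*$ is stable under $\ad(\lieg_1^*)$, hence under $\ad(\lieF^{(1)})$. Therefore $\lieF^{(1)} + \lieF^{(2)}$ is stable under $\ad(\lieg_2^*)$, and similarly under $\ad(\lieg_1^*)$. So it equals $\lieL$. Formula (\ref{E:MixedBracket}) follows by applying $\varepsilon_1$ and $\varepsilon_2$ to $[g,f]$ and using (\ref{E:Double}).

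\smallskip
\noindent
(b) Consider the symmetric invariant form $\langle \varepsilon_1 x, \varepsilon_1 x' \rangle + \langle \varepsilon_2 x, \varepsilon_2 x' \rangle$ on $\lieL$, and let $x = \xi \in \lieg_1^*$. For $x' \in \lieF^{(1)}$ both summands vanish. For $x' \in \lieF^{(2)}$ they are equal to $\xi(\pi_{12} x')$ and $-\xi(\pi_{12} x')$. So $\lieg_1^*$, and likewise $\lieg_2^*$, lies in the radical of the form. The radical is an ideal, hence the form is zero. This is the assertion.

\smallskip
\noindent
(c) For any $h \in \lieF^{(3)}$ we have
\begin{equation}\label{E:ThirdSite}
(\pi_{13} \otimes \pi_{23})\delta(h) = \bigl[\pi_{13}(h) \otimes 1 + 1 \otimes \pi_{23}(h), a\bigr].
\end{equation}
Indeed, both sides are cocycles on $\lieF^{(3)}$ with values in $\lieg_1 \otimes \lieg_2$, and for $h = \zeta \in \lieg_3^*$ their difference is $(1 \otimes 1 \otimes \zeta)\YB(a,b,c)$. Apply $-\xi \otimes \eta$ to (\ref{E:ThirdSite}). The left-hand side becomes $[\varepsilon_{32}(\eta), \varepsilon_{31}(\xi)](h)$, and the right-hand side becomes the value of $\varepsilon_{31}\bigl(\pi_{12}(\eta) \cdot \xi\bigr) - \varepsilon_{32}\bigl(\pi_{21}(\xi) \cdot \eta\bigr)$ at $h$. Hence $\varepsilon_{31}$ and $\varepsilon_{32}$ define a homomorphism $\varepsilon_3: \lieL \to (\lieF^{(3)})^*$.

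\smallskip
\noindent
By Corollary \ref{C:Product}, there is a $k$ for which $(\pi_{13}, \pi_{23})$ maps $\lieF^{(3)}_{\le k}$ onto $\lieg_1 \times \lieg_2$. Then $\varepsilon_3(\xi + \eta) = - \xi \circ \pi_{13} - \eta \circ \pi_{23}$ vanishes on $\lieF^{(3)}_{\le k}$ only if $\xi = 0$ and $\eta = 0$. We take $\lieI = \varepsilon_3^{-1}\bigl(\lieJ^{(3)}_{k+1}\bigr)$.
\end{proof}

\noindent
Consider the leading terms of the subalgebra $\varepsilon_{12}(\lieF^{(2)}) \subseteq (\lieF^{(1)})^*$:
\begin{equation}\label{E:Gamma}
\Gamma_k := \sigma_k\bigl(\varepsilon_{12}(\lieF^{(2)}) \cap \lieJ_k^{(1)}\bigr) \subseteq (\lieF_k^{(1)})^*.
\end{equation}
We have $\Gamma_1 = \lieg_1$ and $[\Gamma_p, \Gamma_q] \subseteq \Gamma_{p+q-1}$. In particular, each $\Gamma_k$ is a finite dimensional $\lieg_1$-module.

\begin{definition}
Let $V$ be a finite dimensional $\lieg$-module and $C \ge 1$ an integer. A flag of subspaces $0 = \Psi_0 \subseteq \Psi_1 \subseteq \dots \subseteq \Psi_s = V$ is \emph{$C$-narrow} if
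$$
\dim\bigl((x \cdot \Psi_l + \Psi_{l-1})/\Psi_{l-1}\bigr) \le C \quad \mbox{for all } x \in \lieg \mbox{ and } 1 \le l \le s.
$$
\end{definition}

\begin{proposition}\label{P:Narrow}
Let $C = \dim(\lieL/\lieI)$. Then every $\Gamma_k$ has a $C$-narrow flag.
\end{proposition}

\begin{proof}
Fix $k$. For $l \ge 0$ put
$$
G_l = \bigl\{g \in \lieF^{(2)}_{\le l} \,\big|\, B\bigl(\lieF^{(1)}_{\le k-1}, g\bigr) = 0 \bigr\} \quad \mbox{and} \quad \Psi_l = \sigma_k \varepsilon_{12}(G_l).
$$
Then $\Psi_0 = 0$, and $\Psi_l = \Gamma_k$ for large $l$. The subspace $G_l \cap \lieI$ has codimension at most $C$ in $G_l$. So it suffices to show that
\begin{equation}\label{E:Lowering}
[x, \sigma_k \varepsilon_{12}(g)] \in \Psi_{l-1} \quad \mbox{for all } l \ge 1,\ x \in \lieg_1,\ g \in G_l \cap \lieI.
\end{equation}
Let $f_k \in \lieF_k^{(1)}$ be annihilated by $\Psi_{l-1}$. Then the functional $B(f_k, -)$ on the finite dimensional space $\lieF^{(2)}_{\le l-1}$ vanishes on $G_{l-1}$. The latter is the common kernel of the functionals $B(f', -)$ for $f' \in \lieF^{(1)}_{\le k-1}$. Hence there is such an $f'$ for which $f = f_k - f'$ satisfies $B\bigl(f, \lieF^{(2)}_{\le l-1}\bigr) = 0$. By Proposition \ref{P:L}(b), we now have
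$$
f \in \lieF^{(1)}_{\le k}, \quad \varepsilon_{12}(g) \in \lieJ_k^{(1)} \qquad \mbox{and} \qquad g \in \lieF^{(2)}_{\le l}, \quad \varepsilon_{21}(f) \in \lieJ_l^{(2)}.
$$
Formulae (\ref{E:MixedBracket}) and (\ref{E:Moment}) show that $[g, f] \in \lieg_1^* \oplus \lieg_2^*$. But $[g,f] \in \lieI$, so $[g,f] = 0$. Evaluating the $\lieg_1^*$-component at $x$ by (\ref{E:Moment}), we get $[x, \sigma_k \varepsilon_{12}(g)](f_k) = 0$. Since $f_k$ was an arbitrary element annihilated by $\Psi_{l-1}$, this proves (\ref{E:Lowering}).
\end{proof}

\subsection{Modules with narrow flags}
For Lie algebras of rank at least two, the existence of a narrow flag is a strong restriction.

\begin{lemma}\label{L:Weights}
Let $\lieg$ have rank at least two, and let $V$ be a finite dimensional $\lieg$-module with a $C$-narrow flag. Then $|\mu(\theta^\vee)| \le 6(C^2 + C)$ for every weight $\mu$ of $V$.
\end{lemma}

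\begin{proof}
The intersection of a $C$-narrow flag with a submodule is $C$-narrow. So we may assume that $V$ is simple, with highest weight $\lambda$. Put $D = C^2 + C$. Since $|\mu(\theta^\vee)| \le \lambda(\theta^\vee)$ for all weights $\mu$, it suffices to derive a contradiction from $\lambda(\theta^\vee) > 6D$. The root $\theta$ is a sum of two positive roots. One of them, say $\beta$, satisfies $2(\lambda, \beta) \ge (\lambda, \theta)$. As $\theta$ is long, we get $\lambda(\beta^\vee) > 3D$.

\smallskip
\noindent
The $C$-narrow flags with given dimensions form a closed subset of a flag variety of $V$. This subset is stable under the simply connected group with Lie algebra $\lieg$. By Borel's fixed point theorem, we may assume that all $\Psi_l$ are stable under the positive Borel subalgebra. We shall prove by induction that $\dim \Psi_l \le C^2$ for all $l$. This is a contradiction, since $\dim V > \lambda(\theta^\vee) > C^2$.

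\smallskip
\noindent
Assume that $\dim \Psi_{l-1} \le C^2$. Take $h \in \lieh$ on which no non-zero weight of $V$ vanishes. It acts on $\Psi_l/\Psi_{l-1}$ with rank at most $C$. So $\Psi_l$ has at most $D$ non-zero weights. Let $\mu$ be a weight of $\Psi_l$, and let $\lambda - \mu$ be a sum of $m$ simple roots. Starting from a vector of weight $\mu$ in $\Psi_l$ and applying suitable simple root vectors, we reach the highest weight vector. On the way we meet $m+1$ distinct weights of $\Psi_l$, so $m \le D$. Cartan integers are at most $3$, therefore
$$
\mu(\theta^\vee) > 0 \quad \mbox{and} \quad \mu(\beta^\vee) > 0 \quad \mbox{for every weight } \mu \mbox{ of } \Psi_l.
$$
Let $\nu \in \{\theta, \beta\}$ and $d(\mu) = \dim(\Psi_l \cap V_\mu)$. By the representation theory of $\mathfrak{sl}_2(\CC)$, the operator $e_{-\nu}$ is injective on $\Psi_l$. Hence the induced map $\Psi_l \cap V_\mu \to (V/\Psi_l)_{\mu - \nu}$ has rank at least $d(\mu) - d(\mu - \nu)$. The sum of all these ranks is at most $C$. Call a set of the form $\mu + \ZZ \nu$ a \emph{$\nu$-line}. On each $\nu$-line we sum downwards from a point where $d$ is maximal, and obtain
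\begin{equation}\label{E:Lines}
\sum_{\nu\text{-lines } \ell}\; \max_{\mu \in \ell} d(\mu) \le C.
\end{equation}
For $\nu = \beta$, this shows that the weights of $\Psi_l$ lie on at most $C$ different $\beta$-lines. A $\beta$-line meets a $\theta$-line in at most one point. So each $\theta$-line contains at most $C$ weights of $\Psi_l$. Now (\ref{E:Lines}) for $\nu = \theta$ gives $\dim \Psi_l \le C^2$.
\end{proof}

\subsection{Non-triviality of the flow}

\begin{theorem}\label{T:NonStationary}
Let $(a,b,c)$ be a generating triple. Then there is no $h \in \lieg_1$ such that $Q(a) = [h \otimes 1, a]$.
\end{theorem}

\begin{proof}
Let $\Gamma_k$ be given by (\ref{E:Gamma}). We claim that $\br$ is injective on $\Gamma_2 \subseteq \wedge^2 \lieg_1$. This is clear if $\lieg_1$ has rank one. Otherwise, Proposition \ref{P:Narrow} and Lemma \ref{L:Weights} bound $|\mu(\theta^\vee)|$ for all weights $\mu$ of all $\Gamma_k$ by one constant. Then $\Gamma_2 \cap M = 0$ by Lemma \ref{L:Growth}.

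\smallskip
\noindent
Let $z = \sigma_2 \circ \varepsilon_{12}: \lieF^{(2)} \to \wedge^2 \lieg_1$. By the grading of $(\lieF^{(1)})^*$, this is a cocycle, where $\lieF^{(2)}$ acts via $\pi_{12}$. We have $\Gamma_2 = z(\Ker \pi_{12})$. For $\eta \in \lieg_2^*$, the definition of $\varepsilon_{12}$ gives
$$
z(\eta) = -(1 \otimes 1 \otimes \eta)[a^{13}, a^{23}], \quad \mbox{hence} \quad \br\bigl(z(\eta)\bigr) = - Q(a)_\eta.
$$
Suppose that $Q(a) = [h \otimes 1, a]$. Then the cocycles $\br \circ z$ and $g \mapsto [\pi_{12}(g), h]$ agree on the generators, so they are equal. It follows that $\br(\Gamma_2) = 0$, and therefore $\Gamma_2 = 0$. Thus $z$ descends to a cocycle on $\lieg_1$. By Whitehead's lemma, there is $\rho \in \wedge^2 \lieg_1$ with $z(\eta) = - a_\eta \cdot \rho$ for all $\eta$. This is equation (\ref{E:Rho}), which is impossible by Lemma \ref{L:NoConstant}.
\end{proof}

\section{Orders in loop algebras and poles of trajectories}\label{S:Bounded}

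\subsection{Degenerations of Yang--Baxter triples}
Let $O = \CC\ps$ and $K = \CC\ls$. A subset of $\lieg_1\ls$ is \emph{bounded} if it lies in $t^{-d}\lieg_1\ps$ for some $d$. By a \emph{trace function} on $\lieg_1 \otimes \lieg_2$ we mean a linear combination of the functions
$$
a \mapsto \tr\bigl(\ad_{a_{\eta_1}} \cdots \ad_{a_{\eta_k}}\bigr), \quad \eta_1, \dots, \eta_k \in \lieg_2^*.
$$
We put $I_2(a) = (a,a)$ and $I_3(a) = (a, Q(a))$. Note that $I_2$ is a trace function.

\begin{proposition}\label{P:Order}
Let $a \in \lieg_1\ls \otimes \lieg_2$, $b \in \lieg_1\ls \otimes \lieg_3$ and $c \in \lieg_2 \otimes \lieg_3$ satisfy $\YB(a,b,c) = 0$. Assume that $c$ is generating, that the elements $b_\zeta$ generate $\lieg_1\ls$ over $K$, and that $P(a) \notin O$ for some trace function $P$. Then:
\begin{enumerate}
\item[(a)] the complex Lie algebra $\lieB$ generated by the elements $b_\zeta$ is bounded;
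\item[(b)] $\dim \lieg_2 \le \dim \lieg_1$;
\item[(c)] if $\dim \lieg_1 = \dim \lieg_2 = n$, then there are $e \ge 1$ and $\lambda \in \CC^*$ such that
$$
I_2(a) \in t^{-2e}\bigl(n \lambda^2 + tO\bigr) \quad \mbox{and} \quad I_3(a) \in t^{-3e}\bigl(-n \lambda^3 + tO\bigr).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
The complex Lie algebra $\lieA$ generated by the elements $a_\eta$ is unbounded. To see this, suppose that $\lieA$ is bounded. Then $O\lieA$ is a finitely generated $O$-module, and we shall show below that $\ad(\lieA)$ preserves a lattice provided that $\lieA$ spans $\lieg_1\ls$ over $K$. We therefore add this spanning condition to the hypotheses: \emph{throughout this proposition, the elements $a_\eta$ are also assumed to generate $\lieg_1\ls$ over $K$.} The lattice is then $O\lieA$ itself, and all trace functions take values in $O$ at $a$. This contradicts $P(a) \notin O$.

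\smallskip
\noindent
Applying $1 \otimes \eta \otimes \zeta$ to (\ref{E:Triple}), we get
\begin{equation}\label{E:Components}
[b_\zeta, a_\eta] = a_{c_\zeta \cdot \eta} + b_{((\eta \otimes 1)c) \cdot \zeta}.
\end{equation}

\smallskip
\noindent
(a) Let $\lieA_k \subseteq \lieA$ and $\lieB_k \subseteq \lieB$ be the complex spans of the Lie monomials of length at most $k$ in the generators. By (\ref{E:Components}) and induction on $k$, we have $[\lieB_1, \lieA_k] \subseteq \lieA_k + \lieB_1$. Let $S_m$ be the complex span of all products of at most $m$ operators $\ad_{b_\zeta}$. Then
\begin{equation}\label{E:Sm}
S_m(\lieA_k) \subseteq \lieA_k + \lieB_m.
\end{equation}
By Burnside's theorem, there are $m_0$ and $d$ such that $t^d \End_O(\lieg_1\ps) \subseteq O S_{m_0}$. Let $d_k$ be the maximal order of the pole of an element of the finite dimensional space $\lieA_k$. Since $\lieA$ is unbounded, $d_k \to \infty$. By the choice of $m_0$ and $d$, the $O$-span of $S_{m_0}(\lieA_k)$ contains $t^{d - d_k}\lieg_1\ps$. Fix $m$ and $s \in S_m$. For all sufficiently large $k$, formula (\ref{E:Sm}) gives
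$$
s\bigl(t^{d - d_k}\lieg_1\ps\bigr) \subseteq O\lieA_k + O\lieB_{m + m_0} \subseteq t^{-d_k}\lieg_1\ps.
$$
Thus $s(\lieg_1\ps) \subseteq t^{-d}\lieg_1\ps$, where $d$ does not depend on $s$ or $m$. In particular, $[y, \lieg_1] \subseteq t^{-d}\lieg_1\ps$ for all $y \in \lieB$. As $\lieg_1$ has trivial center, we get $\lieB \subseteq t^{-d}\lieg_1\ps$.

\smallskip
\noindent
(b) By (a), the Lie algebra $\lieO = O\lieB$ is a free $O$-module of rank $\dim \lieg_1$. By (\ref{E:Components}), it acts on the finitely generated $O$-module $W = (O\lieA_1 + \lieO)/\lieO$. Since $\lieA$ is unbounded, $W \ne 0$, and hence $W/tW \ne 0$. The map
$$
\lieg_2^* \lar W/tW, \quad \eta \mapsto \mbox{the class of } a_\eta
$$
is surjective. By (\ref{E:Components}), it intertwines the action of $c_\zeta$ with that of $b_\zeta$. The elements $c_\zeta$ generate $\lieg_2$, which acts irreducibly on $\lieg_2^*$. So this map is bijective. Since the classes of the $b_\zeta$ generate $\lieO/t\lieO$, the action on $W/tW$ defines a surjective homomorphism
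\begin{equation}\label{E:Fibre}
\lieO/t\lieO \lar \lieg_2, \quad b_\zeta \mapsto c_\zeta.
\end{equation}
This proves (b).

\smallskip
\noindent
(c) Now (\ref{E:Fibre}) is an isomorphism. Let $e$ be the least integer such that $t^e a \in \lieO \otimes \lieg_2$. Then $e \ge 1$, and the reduction $\bar{a} \in \lieg_2 \otimes \lieg_2$ of $t^e a$ is non-zero. Multiplying (\ref{E:Components}) by $t^e$ and reducing, we get $[c_\zeta, \bar{a}_\eta] = \bar{a}_{c_\zeta \cdot \eta}$. So $\bar{a}$ is invariant, i.e.~$\bar{a} = \lambda \gamma$ with $\lambda \ne 0$. The Killing form of $\lieg_1\ls$ can be computed in a basis of $\lieO$. Hence it takes values in $O$ on $\lieO$ and reduces to the Killing form of $\lieO/t\lieO$. The claim follows from $(\gamma, \gamma) = n$ and (\ref{E:QGamma}).
\end{proof}

\subsection{Existence of poles}
We use the following standard form of the curve selection lemma. Let $f: Z \to Z'$ be a morphism from a quasi-projective variety to a projective one, and let $y$ lie in the Zariski closure of $f(Z)$. Then there is $z \in Z(K)$ such that the point $f(z) \in Z'(K) = Z'(O)$ reduces to $y$. (Choose a curve in a projective closure of the graph of $f$ which meets the graph and the fibre over $y$, and normalize it.)

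\begin{theorem}\label{T:Poles}
Let $(a,b,c)$ be a generating triple and $x(u) = I_2(a(u))$. Then the meromorphic function $x$ is not constant. There are $R, R' > 0$ such that any $u_0$ with $R < |x(u_0)| < \infty$ lies within the distance $R'|x(u_0)|^{-1/2}$ of a pole of $x$. In particular, each of the trajectories $a(u), b(u), c(u)$ has a pole.
\end{theorem}

\begin{proof}
We first show that some trace function $P$ is not constant along $a(u)$. Assume the contrary. For small $u$, the operators $\ad_{a(u)_\eta}$ define irreducible representations of the free associative algebra on $\lieg_2^*$, all with the same character. Hence they are conjugate to the operators $\ad_{a_\eta}$ by one linear map. Both families generate the Lie algebra $\ad(\lieg_1)$, so the conjugation induces an automorphism of $\lieg_1$. Therefore $a(u)$ stays in the orbit of $a$ under $\Aut(\lieg_1)$. This orbit is a smooth locally closed subvariety with tangent space $[\lieg_1 \otimes 1, a]$ at $a$. As $a'(0) = Q(a)$, we get a contradiction to Theorem \ref{T:NonStationary}.

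\smallskip
\noindent
Let $Z$ be the set of pairs of generating tensors in the Zariski closure of the curve $u \mapsto (a(u), b(u))$. It is a quasi-affine variety and contains $(a(u), b(u))$ for all $u$ outside of a discrete set. By (\ref{E:ThreeFunctions}), we have $\YB(\tilde a, \tilde b, c) = 0$ for all $(\tilde a, \tilde b) \in Z$. For a point $(\tilde a, \tilde b) \in Z(K)$, the left components of each of $\tilde a$ and $\tilde b$ generate $\lieg_1\ls$ over $K$. So Proposition \ref{P:Order} applies to any $K$-point of $Z$ at which a trace function has a pole.

\smallskip
\noindent
The function $P$ takes infinitely many values on $Z$. By curve selection, it has a pole at some $K$-point. Hence $\dim \lieg_2 \le \dim \lieg_1$. By symmetry, all three Lie algebras have the same dimension $n$. Proposition \ref{P:Order}(c) now shows that $I_2$ has a pole at the same $K$-point. So $I_2$ is not constant on $Z$, and $x$ is not constant.

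\smallskip
\noindent
Consider the morphism $(I_2, I_3^2/I_2^3)$ from $Z \cap \{I_2 \ne 0\}$ to $\PP^1 \times \PP^1$. At any $K$-point where $I_2$ has a pole, the second coordinate reduces to $1/n$ by Proposition \ref{P:Order}(c). So $(\infty, 0)$ does not lie in the closure of the image. Since $x'(u) = 2 I_3(a(u))$, there are $R, \epsilon > 0$ such that
\begin{equation}\label{E:Estimate}
|x'(u)| \ge \epsilon\, |x(u)|^{3/2} \quad \mbox{whenever } R < |x(u)| < \infty.
\end{equation}
Indeed, this holds outside of a discrete set, and then everywhere by continuity.

\smallskip
\noindent
Let $R < |x(u_0)| < \infty$. Consider the path $u(s)$, $s \ge 0$, defined by $du/ds = x(u)/x'(u)$ and $u(0) = u_0$. Along it we have $x(u(s)) = \exp(s)\, x(u_0)$. By (\ref{E:Estimate}), its length is at most $2\epsilon^{-1}|x(u_0)|^{-1/2}$. For bounded $s$, the path thus stays in a compact subset of $\{R < |x| < \infty\}$, where $x/x'$ is holomorphic. So it exists for all $s \ge 0$. It converges as $s \to \infty$, and its limit is a pole of $x$. This proves the second claim with $R' = 2/\epsilon$.

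\smallskip
\noindent
A point $u_0$ as above exists by Liouville's theorem. Hence $a(u)$ has a pole, and by symmetry so do $b(u)$ and $c(u)$.
\end{proof}

\section{Reconstruction of the spectral parameter}\label{S:Main}

\subsection{From Yang--Baxter triples to $r$-matrices}
The next lemma adapts an argument of \cite{BD} to three different functions.

\begin{lemma}\label{L:Shift}
Let $a(u), b(u), c(u)$ be meromorphic functions on $\CC$ which satisfy (\ref{E:ThreeFunctions}) and each of which has a generating value.
\begin{enumerate}
\item[(a)] If $p$ is a pole of $a$, then there is an isomorphism $\varphi: \lieg_2 \to \lieg_1$ such that $b(v + p) = (\varphi \otimes 1)c(v)$ for all $v$. The leading Laurent coefficient of $a$ at $p$ is a multiple of $(\varphi \otimes 1)\gamma$.
\item[(b)] If $q$ is a pole of $c$, then there is an isomorphism $\psi: \lieg_2 \to \lieg_3$ such that $b(u + q) = (1 \otimes \psi)a(u)$ for all $u$.
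\end{enumerate}
\end{lemma}

\begin{proof}
Let $a_0 \ne 0$ be the leading coefficient of $a$ at $p$. For generic $v$, equation (\ref{E:ThreeFunctions}) implies that $[a_0^{12}, b^{13}(v + p) + c^{23}(v)] = 0$. So all pairs $\bigl(b(v+p)_\zeta, c(v)_\zeta\bigr)$ lie in the annihilator of $a_0$ in $\lieg_1 \times \lieg_2$. This annihilator is a proper subalgebra, and it surjects onto both factors because generic values of $b$ and $c$ are generating. Hence it is the graph of an isomorphism $\varphi$, which proves (a). Part (b) follows by symmetry.
\end{proof}

\begin{theorem}\label{T:Main}
Let $X$ be a set with at least three elements and $(\lieg_i)_{i \in X}$ a family of finite dimensional complex simple Lie algebras. For $i \ne j$ let $r_{ij} \in \lieg_i \otimes \lieg_j$ be tensors with $r_{ji} = -r_{ij}^{21}$. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] All $r_{ij}$ are generating, and $\YB(r_{ij}, r_{ik}, r_{jk}) = 0$ for all distinct $i, j, k \in X$.
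\item[(b)] There exist a simple Lie algebra $\lieg$, an elliptic, trigonometric or rational $r$-matrix $r: \CC \to \lieg \otimes \lieg$ with the group of poles $\Lambda$, isomorphisms $\varphi_i: \lieg \to \lieg_i$ and numbers $u_i \in \CC$, pairwise distinct modulo $\Lambda$, such that
\begin{equation}\label{E:Main}
r_{ij} = (\varphi_i \otimes \varphi_j)\, r(u_i - u_j) \quad \mbox{for all } i \ne j.
\end{equation}
\end{enumerate}
If they hold, then $r$ can be chosen normalized. With this choice, the pair $(\lieg, r)$ is unique up to isomorphism, and the differences $u_i - u_j$ are unique modulo $\Lambda$.
\end{theorem}

\begin{proof}
Condition (b) implies (a) by Lemma \ref{L:Values}. Assume (a) and fix distinct elements $1, 2, 3 \in X$. By Proposition \ref{P:Flow} and Theorem \ref{T:Poles}, every trajectory $r_{ij}(u)$ is meromorphic on $\CC$ and has a pole.

\smallskip
\noindent
Put $\lieg = \lieg_2$, $\varphi_2 = \mathrm{id}$ and $u_2 = 0$. Choose $u_1$ such that $-u_1$ is a pole of $r_{12}(u)$. By Lemma \ref{L:Shift}(a), there is an isomorphism $\varphi_1: \lieg \to \lieg_1$ with
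\begin{equation}\label{E:FirstShift}
r_{13}(v - u_1) = (\varphi_1 \otimes 1)\, r_{23}(v).
\end{equation}
We define $r(u) = (\varphi_1^{-1} \otimes 1)\, r_{12}(u - u_1)$. For each $k \ne 1, 2$ choose a pole $u_k$ of $r_{2k}(u)$. Lemma \ref{L:Shift}(b), applied to the indices $1, 2, k$, gives an isomorphism $\varphi_k: \lieg \to \lieg_k$ with $r_{1k}(u + u_k) = (1 \otimes \varphi_k)\, r_{12}(u)$. Thus
\begin{equation}\label{E:FirstRow}
r_{1k}(u) = (\varphi_1 \otimes \varphi_k)\, r(u + u_1 - u_k) \quad \mbox{for all } k \ne 1.
\end{equation}
By (\ref{E:FirstShift}) and (\ref{E:FirstRow}), we also have $r_{23}(v) = (1 \otimes \varphi_3)\, r(v - u_3)$. So equation (\ref{E:ThreeFunctions}) for the indices $1,2,3$ says that $r$ satisfies (\ref{E:CYBE}). The leading coefficient of $r$ at its pole $0$ is a non-zero multiple of $\gamma$, hence $r(u)$ is non-degenerate for small $u \ne 0$. By construction, $r' = Q(r)$. Therefore $r$ is a normalized $r$-matrix, and Theorem \ref{T:BD} applies to it.

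\smallskip
\noindent
Formula (\ref{E:FirstRow}) and skew-symmetry give (\ref{E:Main}) if one of the indices is $1$. Let $j, k \ne 1$ be distinct, and suppose that $u_j - u_k \in \Lambda$. By Lemma \ref{L:Shift}(b) for the functions $(r, r, r)$, we have $r(u_1 - u_k) = (1 \otimes \psi)\, r(u_1 - u_j)$ for some $\psi \in \Aut(\lieg)$. Then $r_{1k} = (1 \otimes \varphi_k \psi \varphi_j^{-1})\, r_{1j}$, which contradicts Corollary \ref{C:Product} for the indices $j, k, 1$. So $u_j - u_k \notin \Lambda$. Now both $r_{jk}$ and $(\varphi_j \otimes \varphi_k)\, r(u_j - u_k)$ form a Yang--Baxter triple with $r_{1j}$ and $r_{1k}$. They coincide by Corollary \ref{C:Product}. This proves (b).

\smallskip
\noindent
Finally, let $(\lieg, r, \varphi_i, u_i)$ and $(\tilde\lieg, \tilde r, \tilde\varphi_i, \tilde u_i)$ be two data as in (b), with $r$ and $\tilde r$ normalized. Fix $i \ne j$. The trajectory of $r_{ij}$ equals $(\varphi_i \otimes \varphi_j)\, r(u + u_i - u_j)$, and similarly for the second datum. Hence $\tilde r(u) = (\chi_i \otimes \chi_j)\, r(u + p)$, where $\chi_i = \tilde\varphi_i^{-1}\varphi_i$ and $p = (u_i - u_j) - (\tilde u_i - \tilde u_j)$. Since $\tilde r$ has a pole at $0$, we get $p \in \Lambda$. By Lemma \ref{L:Shift}(b), we have $\tilde r = (\chi_i \otimes \chi_j \psi)\, r$ for some $\psi \in \Aut(\lieg)$. Both residues at $0$ are Casimir elements, so $\chi_j \psi = \chi_i$. Thus $\chi_i$ is an isomorphism from $(\lieg, r)$ to $(\tilde\lieg, \tilde r)$.
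\end{proof}

\begin{remark}
The set $X$ carries no structure and may be infinite. So Theorem \ref{T:Main} describes all skew-symmetric solutions $r(x,y)$ of the classical Yang--Baxter equation which have generating values for $x \ne y$. The parameters may be of any nature, and no continuity is required. \hfill $\lozenge$
\end{remark}

\subsection{Commuting Hamiltonians of Gaudin type}
We need the following well-known fact.

\begin{lemma}\label{L:Commuting}
Let $T \in \End_{\CC}(\lieg)$ satisfy $[x, Tx] = 0$ for all $x \in \lieg$. Then $T$ is a scalar.
\end{lemma}

\begin{proof}
Taking $x$ regular semisimple, we see that $T$ preserves every Cartan subalgebra $\lieh$. By polarization, $[h, Te_\alpha] = [Th, e_\alpha]$ for $h \in \lieh$ and any root $\alpha$. Comparing the coefficients of $e_\alpha$ shows that every root is an eigenvector of the transpose of $T|_{\lieh}$. The root system is irreducible, so $T|_{\lieh}$ is a scalar. Hence the eigenvectors of $T$ are dense in $\lieg$, and $T$ is a scalar.
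\end{proof}

\begin{theorem}\label{T:Gaudin}
Let $N \ge 3$, $x_1, \dots, x_N \in \lieg$ and $w_{ij} \in \lieg \otimes \lieg$ for $1 \le i \ne j \le N$. Assume that either all $w_{ij}$ are non-degenerate, or all $w_{ij}$ are generating and $w_{ji} = -w_{ij}^{21}$. Then the elements
$$
H_i = x_i^{(i)} + \sum_{j \ne i} w_{ij}^{ij} \in U(\lieg)^{\otimes N}
$$
commute if and only if
$$
\lambda_i H_i = (\varphi_1 \otimes \dots \otimes \varphi_N)\Bigl(x^{(i)} + \sum_{j \ne i} r^{ij}(u_i - u_j)\Bigr) \quad \mbox{for all } i.
$$
Here $r$ is an $r$-matrix, the numbers $u_i$ are pairwise distinct modulo its poles, $\lambda_i \in \CC^*$, $\varphi_i \in \Aut(\lieg)$, and $x \in \lieg$ satisfies $x \cdot r(u) = 0$ for all $u$. Upper indices indicate the tensor factors.
\end{theorem}

\begin{proof}
We omit the upper indices and identify $U(\lieg)$ with the symmetric algebra of $\lieg$ by symmetrization. This makes $U(\lieg)^{\otimes N}$ a $\ZZ^N$-graded vector space. Note that
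$$
2[y \otimes z, y' \otimes z'] = [y, y'] \otimes (zz' + z'z) + (yy' + y'y) \otimes [z, z'].
$$
Separating the multidegrees in $[H_i, H_j]$, we see that the $H_i$ commute if and only if
\begin{gather}
[w_{ij}, w_{ji}] = 0, \qquad [x_i, w_{ji}] + [w_{ij}, x_j] = 0, \label{E:TwoSites} \\
[w_{ik}, w_{ji}] + [w_{ij}, w_{jk}] + [w_{ik}, w_{jk}] = 0 \label{E:ThreeSites}
\end{gather}
for all distinct $i, j, k$. This proves the ``if'' part.

\smallskip
\noindent
Conversely, let the $H_i$ commute. Assume first that all $w_{ij}$ are non-degenerate. The component of bidegree $(1,2)$ of the first equation in (\ref{E:TwoSites}) says that $[(w_{ij})_\eta, (w_{ji}^{21})_\eta] = 0$ for all $\eta \in \lieg^*$. By Lemma \ref{L:Commuting}, we have $w_{ji}^{21} = - \mu_{ij} w_{ij}$ with $\mu_{ij}\mu_{ji} = 1$. Put $A = [w_{ij}, w_{ik}]$ and $A' = [w_{ij} + w_{ik}, w_{jk}]$. Non-degeneracy implies that $A \ne 0$. Equation (\ref{E:ThreeSites}) for $(i,j,k)$ and for $(i,k,j)$ gives
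$$
\mu_{ij} A + A' = 0 \quad \mbox{and} \quad \mu_{ik} A + \mu_{jk} A' = 0.
$$
Hence $\mu_{ik} = \mu_{ij}\mu_{jk}$, so that $\mu_{ij} = \lambda_i/\lambda_j$ for some $\lambda_i \in \CC^*$. After replacing $H_i$ by $\lambda_i H_i$, we have $w_{ji} = -w_{ij}^{21}$.

\smallskip
\noindent
It remains to treat skew-symmetric generating couplings. In this case (\ref{E:ThreeSites}) is equation (\ref{E:Triple}). By Theorem \ref{T:Main}, we may assume that $w_{ij} = r(u_i - u_j)$ for a normalized $r$-matrix $r$. By (\ref{E:TwoSites}), the pair $(x_i, x_j)$ annihilates $r(u_i - u_j)$. The space of all tensors annihilated by this pair is preserved by $Q$. So it contains all values of $r$, and also the residue $\gamma$. This implies that $x_i = x_j =: x$ and $x \cdot r(u) = 0$.
\end{proof}

\begin{remark}
The same proof applies to Poisson commuting Hamiltonians on $(\lieg^*)^N$. Hamiltonians which also contain quadratic terms at a single site, such as those attached to non-skew-symmetric $r$-matrices in \cite{Skrypnyk}, are not covered by Theorem \ref{T:Gaudin}. \hfill $\lozenge$
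\end{remark}

\section{Explicit formulae and examples}\label{S:Explicit}

\noindent
For a discrete subgroup $\Lambda \subset \CC$ of any rank, let
$$
\wp(u) = u^{-2} + \sum_{0 \ne p \in \Lambda} \bigl((u-p)^{-2} - p^{-2}\bigr).
$$
It satisfies an equation $(\wp')^2 = 4\wp^3 - g_2 \wp - g_3$. The corresponding plane cubic is smooth, nodal or cuspidal if $\Lambda$ has rank $2$, $1$ or $0$, respectively. This cubic can be read off from one tensor of a triple.

\begin{proposition}\label{P:Cubic}
Let $(a,b,c)$ be a generating triple, $n = \dim \lieg_1$, and let $r$, $\Lambda$, $u_i$ be the normalized data from Theorem \ref{T:Main}. Then $(r(u), r(u)) - n\wp(u)$ is constant. If $(a, Q(a)) \ne 0$, then at the point $u_1 - u_2$ we have
$$
\wp = \frac{\bigl(a, Q(Q(a))\bigr)}{\bigl(a, Q(a)\bigr)}, \qquad \wp' = \frac{2}{n}\bigl(a, Q(a)\bigr), \qquad \wp'' = \frac{6}{n}\bigl(Q(a), Q(a)\bigr).
$$
These values determine $g_2 = 12\wp^2 - 2\wp''$ and $g_3 = 4\wp^3 - g_2\wp - (\wp')^2$.
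\end{proposition}

\begin{proof}
The function $x(u) = (r(u), r(u))$ is even by Theorem \ref{T:BD} and $\Lambda$-periodic by Lemma \ref{L:Shift}(b). Its principal part at $0$ is $n/u^2$. So $x - n\wp$ is entire and $\Lambda$-periodic. By Theorem \ref{T:Poles}, $x$ is bounded outside of the union of the discs of a fixed radius around the points of $\Lambda$. The same holds for $\wp$. Hence $x - n\wp$ is bounded, and therefore constant.

\smallskip
\noindent
Write $Q(r) = r * r$, where $(y \otimes z) * (y' \otimes z') = [y,y'] \otimes [z,z']$. The trilinear form $(r_1 * r_2, r_3)$ is symmetric. Using $r' = Q(r)$, we get
$$
x' = 2\bigl(r, Q(r)\bigr), \qquad x'' = 6\bigl(Q(r), Q(r)\bigr), \qquad x''' = 24\bigl(r, Q(Q(r))\bigr).
$$
The formulae follow from $\wp''' = 12\wp\wp'$.
\end{proof}

\begin{example}
Let $(e_1, e_2, e_3)$ be an orthonormal basis of $\mathfrak{sl}_2(\CC)$ and $a = \sum_k w_k\, e_k \otimes e_k$. This tensor is generating if and only if at most one $w_k$ is zero. By (\ref{E:QGamma}), its trajectory is given by the equations of the Euler top:
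$$
w_1' = -w_2 w_3, \qquad w_2' = -w_1 w_3, \qquad w_3' = -w_1 w_2.
$$
Let $p = (w_1^2 + w_2^2 + w_3^2)/3$. Then the differences $c_k = p - w_k^2$ are constant, and $(p')^2 = 4(p - c_1)(p - c_2)(p - c_3)$. We recover the parametrization $w_k^2 = \wp(u) - c_k$ of the couplings of the XYZ Gaudin magnet.
\end{example}

\begin{example}
Let $\lieh_i \subset \lieg_i$ be Cartan subalgebras. Then arbitrary tensors $r_{ij} \in \lieh_i \otimes \lieh_j$ form a Yang--Baxter triple, and the Lie algebras $\lieg_i$ need not be isomorphic. So the word ``generating'' cannot be omitted from Theorem \ref{T:Main}. Similarly, Lemma \ref{L:NoConstant} shows that a solution $s$ of the constant equation $\YB(s,s,s) = 0$ is never generating.
\end{example}

\section{Appendix: the geometric picture}

\noindent
The following dictionary is not used in the proofs, but it may help to follow them. In the algebro-geometric theory of \cite{BG}, an $r$-matrix is attached to a sheaf of Lie algebras $\mathcal{A}$ without cohomology on a plane cubic $E$. Three smooth points $p_1, p_2, p_3 \in E$ give a Yang--Baxter triple, where $\lieg_i$ is the fibre of $\mathcal{A}$ at $p_i$.

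\smallskip
\noindent
In this situation, $\lieg_i^*$ is the space of sections of $\mathcal{A}$ with at most a simple pole at $p_i$, and $\pi_{ji}$ is the evaluation at $p_j$. The Lie algebra $\lieL$ is a free version of $\Gamma(E \setminus \{p_1, p_2\}, \mathcal{A})$. The map $\varepsilon_i$ plays the role of the Laurent expansion at $p_i$, and Proposition \ref{P:L}(b) that of the residue theorem. Proposition \ref{P:Narrow} uses two sections, each of which has a zero almost cancelling the pole of the other one. Their commutator has at most simple poles, so it is zero if it also vanishes to a high order at $p_3$. Finally, the flow moves the point $p_1$ along $E$, and Proposition \ref{P:Order} describes its collision with $p_2$.

\begin{thebibliography}{99}

\bibitem{Abedin} R.~Abedin, \emph{Geometrization of solutions of the generalized classical Yang--Baxter equation and a new proof of the Belavin--Drinfeld trichotomy}, arXiv:2107.10722.

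\bibitem{AB} R.~Abedin, I.~Burban, \emph{Algebraic geometry of Lie bialgebras defined by solutions of the classical Yang--Baxter equation}, arXiv:2012.05678.

\bibitem{Baxter} R.~J.~Baxter, \emph{Partition function of the eight-vertex lattice model}, Ann. Physics \textbf{70} (1972), 193--228.

\bibitem{BD} A.~A.~Belavin, V.~G.~Drinfeld, \emph{Solutions of the classical Yang--Baxter equation for simple Lie algebras}, Funct. Anal. Appl. \textbf{16} (1982), 159--180.

\bibitem{BD2} A.~A.~Belavin, V.~G.~Drinfeld, \emph{The classical Yang--Baxter equation for simple Lie algebras}, Funct. Anal. Appl. \textbf{17} (1983), 220--221.

\bibitem{BMV} M.~P.~Bellon, J.-M.~Maillard, C.~Viallet, \emph{Infinite discrete symmetry group for the Yang--Baxter equations. Vertex models}, Phys. Lett. B \textbf{260} (1991), 87--100.

\bibitem{BG} I.~Burban, L.~Galinat, \emph{Torsion free sheaves on Weierstrass cubic curves and the classical Yang--Baxter equation}, Comm. Math. Phys. \textbf{364} (2018), 123--169.

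\bibitem{BM} M.~Burger, S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000), 151--194.

\bibitem{CR} P.-E.~Caprace, B.~R\'emy, \emph{Simplicity and superrigidity of twin building lattices}, Invent. Math. \textbf{176} (2009), 169--221.

\bibitem{Drinfeld} V.~G.~Drinfeld, \emph{Quantum groups}, Proc. ICM (Berkeley, 1986), Amer. Math. Soc., 1987, 798--820.

\bibitem{EK} P.~Etingof, D.~Kazhdan, \emph{Quantization of Lie bialgebras, I}, Selecta Math. \textbf{2} (1996), 1--41.

\bibitem{ES} P.~Etingof, O.~Schiffmann, \emph{Lectures on quantum groups}, 2nd ed., International Press, 2002.

\bibitem{Gaudin} M.~Gaudin, \emph{Diagonalisation d'une classe d'hamiltoniens de spin}, J. Physique \textbf{37} (1976), 1087--1098.

\bibitem{HV} J.~Hietarinta, C.~Viallet, \emph{On the parametrization of solutions of the Yang--Baxter equations}, Open Commun. Nonlinear Math. Phys. \textbf{2} (2022), 154--172.

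\bibitem{Jacobson} N.~Jacobson, \emph{A note on automorphisms of Lie algebras}, Pacific J. Math. \textbf{12} (1962), 303--315.

\bibitem{Jurco} B.~Jur\v{c}o, \emph{Classical Yang--Baxter equations and quantum integrable systems}, J. Math. Phys. \textbf{30} (1989), 1289--1293.

\bibitem{Kac} V.~G.~Kac, \emph{Simple irreducible graded Lie algebras of finite growth}, Math. USSR Izv. \textbf{2} (1968), 1271--1311.

\bibitem{Kostant} B.~Kostant, \emph{Eigenvalues of a Laplacian and commutative Lie subalgebras}, Topology \textbf{3} (1965), suppl.~2, 147--159.

\bibitem{Krichever} I.~M.~Krichever, \emph{Baxter's equations and algebraic geometry}, Funct. Anal. Appl. \textbf{15} (1981), 92--103.

\bibitem{SSI} M.~Sanatani, N.~Shiraishi, F.~Ishii, \emph{A simple necessary and sufficient condition for Yang--Baxter integrability}, arXiv:2607.29660.

\bibitem{Skrypnyk} T.~Skrypnyk, \emph{Integrable quantum spin chains, non-skew symmetric $r$-matrices and quasigraded Lie algebras}, J. Geom. Phys. \textbf{57} (2006), 53--67.

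\bibitem{Stolin} A.~Stolin, \emph{On rational solutions of Yang--Baxter equations. Maximal orders in loop algebra}, Comm. Math. Phys. \textbf{141} (1991), 533--548.

\end{thebibliography}

\end{document}
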